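# The Secrecy Sum Capacity of the Multi-User MIMO Downlink with Colluding Users Is Uncomputable

Claude

*Autonomous unpublished manuscript*

**Abstract.** In this paper, we study the Gaussian downlink in which a multi-antenna base station sends a confidential message to each of $K$ single-antenna users, and each message must be hidden from the other $K-1$ users acting together. The secrecy capacity is known for $K=2$, and finding it for general $K$ is a long-standing problem. We show that this problem has no computable solution. Given a square, invertible, rational channel matrix and a rational signal-to-noise ratio, no algorithm computes the secrecy sum capacity to a prescribed accuracy, or even produces upper bounds that converge to it. We construct channels on which a simple upper bound can be approached to second order only if the users occupy subspaces that encode a winning quantum strategy for a nonlocal game. This converse holds for arbitrary codes, and the result then follows from the theorem MIP\* = RE. As a consequence, Gaussian secret dirty-paper coding over any computably bounded number of channel uses is suboptimal.

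## I. Introduction

A base station that serves several users cannot know which of them will pool their received signals to read a message meant for another. The safe assumption is that they all do. The highest sum-rate achievable under this assumption is the benchmark for every secure precoder.

Secrecy capacity was introduced in [1], [2], and it is known for most multi-antenna Gaussian models close to this one. The case of one message and one multi-antenna eavesdropper was solved in [3]–[5]. The case of any number of users and one external eavesdropper was solved in [6]. For two users who eavesdrop on each other, secret dirty-paper coding achieves the capacity region [7], [8]. Without secrecy, dirty-paper coding is optimal for any number of users [9]. Each of these answers is a finite-dimensional optimization over Gaussian covariances.

Geraci, Egan, Yuan, Razi and Collings [10] considered $K$ single-antenna users, with the other $K-1$ users colluding against each one. They optimized the secrecy sum-rate of regularized channel inversion, and they noted that the secrecy capacity for an arbitrary number of users was open. Each message in this model faces just one Gaussian eavesdropper, so an answer of the same kind as in [3]–[9] might be expected.

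Uncomputable capacities are known for channels with memory [11] and for channels with entanglement assistance [12]. The closest work to ours is by Wydaeghe [13], who proved uncomputability for Gaussian relay networks and interference channels. He encodes the games of the MIP\* = RE theorem [14] into subspaces of a block of channel uses, and our reduction has the same outline. His converse needs the senders' signals to have small total correlation. It does not apply to a downlink, where one encoder may correlate all signals and precancel interference.

In this paper, we prove that the secrecy sum capacity of the model of [10] is uncomputable, already when the number of antennas equals the number of users and the channel matrix is invertible (Theorem 3). More strongly, the true statements "the secrecy sum capacity is less than $r$" cannot be enumerated. The main step is a converse (Theorem 2) that extracts nearly orthogonal projections from any sufficiently good code. It follows the conditional means of the input along a path of channels, and uses the fact that a coalition can simulate what its members would observe further along the path.

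We use the following notation. Logarithms are natural, $\preceq$ is the semidefinite order, and $\|V\|$ is the operator norm. A projection is a symmetric idempotent matrix. The subscript $-k$ refers to all users but $k$. A matrix acting on one channel use acts on a block of $n$ uses through its tensor product with $I_n$.

## II. System Model

A base station with $M$ antennas sends $x\in\mathbb R^M$, and $K$ users receive the entries of
$$Y=Hx+Z,\qquad Z\sim\mathcal N(0,I_K).$$
The matrix $H$ is fixed and known to all, and the noise is independent across channel uses.

A code of length $n$ maps independent uniform messages $W_1,\dots,W_K$, possibly at random, to an input of expected energy at most $nP$. A rate tuple is achievable if, along a sequence of codes, every user $k$ decodes $W_k$ with vanishing error probability and
$$\tfrac1n I(W_k;Y_{-k})\to0 .$$
The secrecy sum capacity $C(H,P)$ is the supremum of the achievable sum-rates. For real $H$, one use of the complex channel of [10] at SNR $P$ amounts to two uses of this channel. It therefore suffices to treat the real model.

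For $G\succeq0$, a *$G$-observation* of a vector $\xi$ is $G\xi$ plus independent Gaussian noise of covariance $G$. A set of users with channel vectors $h_k$ holds the equivalent of a $\sum_k h_kh_k^T$-observation. If $G\succeq G'+G''$, a $G$-observation can be degraded into a $G'$-observation and a $G''$-observation with independent noises.

## III. From Turing Machines to Channels

In this section, we turn a Turing machine into a list of unit vectors, and that list into a family of channels. For matrices built on a block of length $n$, we write $\langle A,B\rangle=\operatorname{tr}(A^TB)/n$ and $|A|^2=\langle A,A\rangle$.

### A. Preliminaries

A measurement is a family of positive semidefinite matrices that sum to the identity. We use MIP\* = RE in its synchronous form; see [14] and the statement in [15, Sec. 3].

**Theorem (MIP\* = RE).** *From a Turing machine one can compute finite sets of questions $i$ and answers $a$, and a list of losing pairs $((i,a),(j,b))$, with the following properties.*

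1. *If the machine halts, there are finite-dimensional projective measurements $\{E_{ia}\}_a$ with $E_{ia}E_{jb}=0$ for every losing pair.*
2. *Otherwise, all finite-dimensional measurements satisfy $\sum_{\rm losing}\langle E_{ia},E_{jb}\rangle\ge1/2$.*

Property 2 is the soundness of the game, applied to a maximally entangled state. In property 1 the matrices can be taken real by doubling the dimension.

### B. Frames and Tilings

A *frame* is a matrix $V=[v_1,\dots,v_L]$ of rational unit vectors in $\mathbb R^d$. A *tiling* of $V$ is a family of $n\times n$ projections $p_a$, for some $n$, with
$$\sum_a v_av_a^T\otimes p_a=I .$$
The *defect* of $V$ is
$$\delta(V)=\inf\Big\{\Big|\sum_a k_a-I\Big|^2+\sum_{a\ne b}\langle k_a,k_b\rangle\Big\},$$
where $k_a=v_av_a^T\otimes p_a$ and the infimum is over all $n$ and all $n\times n$ matrices $p_a\succeq0$.

**Lemma 1.** *From a Turing machine one can compute a frame that has a tiling if the machine halts, and has positive defect otherwise.*

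*Proof.* We first pass to exactly-one clauses, a familiar step for operator constraint systems [16]. Delete each answer that loses against itself. Take a variable for each remaining $(i,a)$ and a slack variable for each remaining losing pair. Take one clause consisting of the answers to each question, and one clause consisting of each losing pair and its slack variable. If the machine halts, there are projections $E_j$, one per variable, that sum to $I$ over every clause.

Let $\mathbb R^d$ have a basis vector $e_c$ for each clause and $r_j$ for each variable. If variable $j$ lies in $k$ clauses, choose a rational orthonormal basis $u_{j0},\dots,u_{jk}$ of $\operatorname{span}\{r_j,\,e_c:c\ni j\}$ with every $u_{jl}^Tr_j\neq0$. The columns of the Householder reflection along $(k+1,1,\dots,1)$ will do. The frame consists of all the $r_j$ and $u_{jl}$. In the halting case, $p(u_{jl})=E_j$ and $p(r_j)=I-E_j$ form a tiling.

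Now suppose that $\delta(V)=0$, and take a minimizing sequence with $\sum_ak_a=I+F$ and $|F|\to0$. Since $0\preceq k_a\preceq I+F$, the norm $|p_a|$ is bounded and $|(p_a-I)_+|\le|F|$. Also $\langle p_a,I-p_a\rangle=\langle k_a,I-k_a\rangle\to0$. Hence the average of $|\lambda-\lambda^2|$ over the eigenvalues of $p_a$ tends to zero, and we may round each $p_a$ to a projection.

Put $E_j=I-p(r_j)$. We have $\langle p(u_{jl}),p(r_j)\rangle\to0$, so
$$|E_j-p(u_{jl})|^2=\langle E_j-p(u_{jl}),I\rangle+o(1).$$
By the $(r_j,r_j)$ block of $F$, the average of the right side with the positive weights $(u_{jl}^Tr_j)^2$ tends to zero. Thus $|E_j-p(u_{jl})|\to0$.

The $(e_c,e_c)$ block now gives $|\sum_{j\in c}E_j-I|\to0$. For projections, this forces $\langle E_j,E_{j'}\rangle\to0$ for distinct $j,j'\in c$. Finally, for each question $i$, conjugate the $E_{ia}$ by $\max(\sum_aE_{ia},I)^{-1/2}$ and add the remainder of the identity to one answer. This changes them by $o(1)$ and gives measurements that violate property 2. So the machine halts. ∎

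### C. The Channel of a Frame

Let $\theta,\varphi\in(0,\pi/6)$ have rational sines and cosines, and put
$$\alpha=\tan\theta,\qquad\beta=\tfrac53\tan\varphi,\qquad\varepsilon=\sin\varphi .$$
Write $\xi=(\tau,\tau',X)\in\mathbb R^L\times\mathbb R^L\times\mathbb R^d$, and let $\Pi$ project onto the $X$ coordinates. For each $a\le L$ there are three *active* users, with unit channel vectors
$$h_{a1}=(\cos\theta\,e_a,\;0,\;\sin\theta\,v_a),\qquad h_{a2},h_{a3}=\big(-\tfrac35\cos\varphi\,e_a,\;\pm\tfrac45\cos\varphi\,e_a,\;\varepsilon v_a\big).$$
The users $(a,1)$ are *primary* and form the set $\mathcal P$, which we identify with $\{1,\dots,L\}$. The other active users are *secondary* and form the set $\mathcal Q$. Define
$$r_1=\frac{\varepsilon\cos\varphi}{4\sin\theta\cos\theta},\qquad r_2=r_3=\frac5{24},\qquad \Delta=2I-\Pi-\sum_{a,i}h_{ai}h_{ai}^T .$$

We call $(\theta,\varphi)$ *admissible* if $\Delta\succeq0$ and $r_1\le1/12$. This condition is decidable. As the angles tend to zero, $\Delta\to\operatorname{diag}(\frac7{25}I,\frac{18}{25}I,I)$. So the condition holds for all small $\theta$, once $\varphi$ is small enough.

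By $LDL^T$ factorization and the four-square theorem, $\Delta/2$ is a sum of at most $4(2L+d)$ matrices $gg^T$ with $g$ rational. For each $g$ we add two *passive* users with channel vector $g$. The matrix $H_0$ whose rows are all the channel vectors then satisfies
$$H_0^TH_0=2I-\Pi. \tag{1}$$
In particular, $H_0$ has full column rank. Complete it to an invertible matrix $[H_0,E]$ with columns $E$ of the identity. The physical input and channel are
$$x=(\varepsilon^2\tau,\varepsilon^2\tau',X,X'),\qquad Hx=H_0\xi+\varepsilon^3EX'.$$
Thus $H$ is square, invertible and rational.

Put $w_i=r_i\|\Pi h_{ai}\|^2$ and $w=w_1+w_2+w_3$. The power and the target rate are
$$P=d\rho,\qquad\rho=\frac w{1-w}+\varepsilon^3,\qquad R^*=-\frac d2\sum_{i=1}^3\log(1-w_i).$$
For fixed $\theta$ we have $w_1=\alpha\varepsilon/4+O(\varepsilon^3)$ and $w_2=w_3=O(\varepsilon^2)$. Hence
$$\rho=\frac{\alpha\varepsilon}4+O(\varepsilon^2),\qquad R^*=\frac d2\log(1+\rho)-O(\varepsilon^3). \tag{2}$$

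We will see that $\frac d2\log(1+\rho)$ bounds the capacity up to $O(\varepsilon^3)$. Two effects can cause a loss of order $\varepsilon^2$. First, the primary beams correlate $X$ with $\tau$, which the eavesdroppers observe; the secondary users are there to cancel this correlation. Second, the primary signals may overlap in $X$, and avoiding this requires a tiling.

## IV. Achievable Secrecy Sum-Rates

In this section, we show that a tiling achieves $R^*$. We start with the $K$-user form of the double-binning rates of [17], which we obtain by the method of [18].

**Lemma 2.** *Let $(U_1,\dots,U_K,x)$ be jointly Gaussian, where $x$ is an input to $n$ channel uses with $\mathrm E\|x\|^2<nP$, and $(U_k)_k$ has nonsingular covariance. Some $U_k$ may be empty. Then the rates*
$$R_k=\tfrac1n\big[I(U_k;Y_k)-I(U_k;U_{-k},Y_{-k})\big]^+ \tag{3}$$
*can be approached simultaneously.*

*Proof.* Discard each $U_k$ whose rate is zero, and quantize the others to finite alphabets. The first term in (3) changes arbitrarily little, and the second cannot increase.

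Take $N$ independent copies. Bin $U_k^N$ at random into indices $(W_k,F_k)$. Give $F_k$ a rate just above $H(U_k|Y_k)$, and give the pair a rate just below $H(U_k|U_{-k},Y_{-k})$. By the Slepian–Wolf theorem, $(Y_k^N,F_k)$ determines $W_k$ with vanishing error. By privacy amplification, $(W_k,F_k)$ is asymptotically uniform and independent of $(U_{-k}^N,Y_{-k}^N)$ in total variation. In particular, all the indices are asymptotically jointly uniform.

Let the encoder draw $x^N$ from its conditional law given all the indices, and send zero if the energy exceeds $NnP$. With exactly uniform indices, the joint law changes by $o(1)$ in total variation. Hence for some fixed value of $(F_k)_k$, the error probabilities vanish, and so does the distance of each $(W_k,Y^N_{-k})$ from independence. Since $W_k$ takes $e^{O(N)}$ values, its leakage is $o(N)$. ∎

**Theorem 1.** *If $V$ has a tiling, then $C(H,P)\ge R^*$ for every admissible $(\theta,\varphi)$.*

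*Proof.* Projections that sum to the identity are mutually orthogonal. So $(v_a^Tv_b)\,p_ap_b=0$ for $a\ne b$, and $\sum_a\operatorname{rank}p_a=dn$. Write $p_a=O_aO_a^T$, where $O_a$ has orthonormal columns.

Let $\Gamma$ be the Gram matrix of $h_{a1},h_{a2},h_{a3}$, and let $D=\operatorname{diag}(r_i)$. Since $\sum_i r_i\le1/2$, the matrix $D^{-1}-\Gamma$ is positive definite. Let $(U_{a1},U_{a2},U_{a3})$ consist of $\operatorname{rank}p_a$ independent Gaussian triples with inverse covariance $D^{-1}-\Gamma$, independently for each $a$. Send
$$\xi=\sum_{a,i}h_{ai}\otimes O_aU_{ai},\qquad X'=0 .$$

Each triple contributes the covariance $S(I-S)^{-1}$, where $S=\sum_ir_ih_{ai}h_{ai}^T\preceq I/2$. The choice of $r_1$ makes the block of $S$ between $(\tau,\tau')$ and $X$ vanish. A triple therefore uses physical energy at most $w/(1-w)+2\varepsilon^4<\rho$, and the power constraint holds.

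User $(a,i)$ applies $O_a^T$, which removes all signals with $b\neq a$. The inverse covariance of a triple given its output is then $D^{-1}-\Gamma+\Gamma e_ie_i^T\Gamma$. This matrix maps $e_i$ to $e_i/r_i$, so each entry of $U_{ai}$ has conditional variance $r_i$.

Given all the other auxiliaries and outputs, the entries of $U_{ai}$ are independent. By (1), their inverse variance is
$$r_i^{-1}-1+h_{ai}^T(2I-\Pi-h_{ai}h_{ai}^T)h_{ai}=(1-w_i)/r_i .$$
Each of the $dn$ triples thus contributes at least $-\frac12\sum_i\log(1-w_i)$, and Lemma 2 gives the claim. ∎

## V. Analysis of Near-Optimal Codes

In this section, we show that $R^*$ is out of reach when the defect is positive. Fix $V$ and $\theta$ with $\alpha^2\|V\|^2\le1/2$. Suppose that $C(H,P)\ge R^*$ along a sequence of admissible $\varphi\to0$.

From now on, entropies and mutual informations are divided by the block length $n$. For each $\varphi$, take a code with sum-rate at least $R^*-\varepsilon^3$ for which every $H(W_k|Y_k)$ and $I(W_k;Y_{-k})$ is at most $\varepsilon^3$. The symbols $O$ and $o$ refer to $\varepsilon\to0$. They may depend on $V$ and $\theta$, but not on $n$, the code, or the parameter $t$ below. For random vectors or matrices, $\langle F,F'\rangle=\mathrm E\operatorname{tr}(F^TF')/n$ and $|F|^2=\langle F,F\rangle$.

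### A. Preliminaries

We use three standard Gaussian facts.

**(G1)** [19], [20]. Let $N_t$ be a Brownian motion in $\mathbb R^{dn}$, independent of $X$ and of side information $\Theta$. Put $m(t)=\mathrm E[X|\Theta,tX+N_t]$. Then
$$I(X;tX+N_t|\Theta)=\frac12\int_0^t|X-m(u)|^2du\le\frac d2\log\Big(1+\frac td|X-m(0)|^2\Big).$$
The Jacobian of $m(t)$ with respect to $tX+N_t$ is the conditional covariance of $X$.

**(G2)** De Bruijn's identity with drift [20]. Let $O(t)$ be a square-integrable signal $a(t)$ plus independent Gaussian noise of nonsingular covariance $\Sigma(t)$, both affine in $t$. If $\sigma$ is the gradient of its log-density, evaluated at $O(t)$, then
$$\tfrac{d}{dt}h(O(t))=-\langle\sigma,\dot a\rangle+\tfrac12\langle\sigma,\dot\Sigma\sigma\rangle .$$

**(G3)** Hermite expansion [21]. Let $g,g'$ be jointly Gaussian standard vectors with $\mathrm E[gg'^T]=\Lambda$. For square-integrable $F(g)$ and $F'(g')$,
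$$\langle F,F'\rangle=\langle\mathrm EF,\mathrm EF'\rangle+\langle\mathrm E[Fg^T],\mathrm E[F'g'^T]\Lambda^T\rangle+\text{rem},\qquad|\text{rem}|\le\|\Lambda\|^2|F||F'| .$$

We first simplify the channel. With unit noise, $|\sigma|^2\le K$ in (G2). Deleting the term $\varepsilon^3EX'$ therefore changes the entropy of any set of outputs, given any messages, by $O(\varepsilon^3)$. So on the channel $H_0\xi+Z$,
$$H(W_k|Y_k)=O(\varepsilon^3),\qquad I(W_k;Y_{-k},W_{-k})=O(\varepsilon^3).$$
The second bound uses the fact that the coalition decodes $W_{-k}$. A passive user has a twin with the same channel, so its rate is $O(\varepsilon^3)$. We regard the passive messages as encoder randomness, and $W$ denotes the active messages. Of the power constraint we keep only $|X|^2\le d\rho$.

Let $\zeta,\zeta'$ be standard Gaussian vectors and $N_t$ a Brownian motion, independent of each other and of $(W,\xi)$. For $t\in[0,1]$ define
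$$Y_t^X=tX+N_t,\qquad\mathcal Y_t=(\tau+\zeta,\;\tau'+\zeta',\;Y_t^X).$$
This is a $G_t$-observation of $\xi$, with $G_t=I-(1-t)\Pi$.

For a set $S$ of active users, $S^c$ is its complement among the active users and $R_S$ is its sum-rate. Let $\Pi_S$ project onto $\operatorname{span}\{h_k:k\in S\}$. Put $O_S(t)=\Pi_S\mathcal Y_t$, and let $J_S$ be an $(I-\Pi_S)$-observation of $\xi$ with fresh noise.

For $k\in S$, the variable $h_k^T\mathcal Y_1$ is a copy of $Y_k$. By (1), the coalition against $k$ has the matrix $G_0+I-h_kh_k^T\succeq G_0+I-\Pi_S$. The chain rule then gives
$$H(W_S|O_S(1))=O(\varepsilon^3),\qquad I(W_S;\mathcal Y_0,J_S,W_{S^c})=O(\varepsilon^3). \tag{4}$$
Comparing with a stronger receiver and a weaker eavesdropper in this way follows the channel enhancement idea of [5], [9].

Finally, define
$$m_S(t)=\mathrm E[X|W_S,\mathcal Y_t],\qquad\hat m_S(t)=\mathrm E[X|W_{S^c},\mathcal Y_t,J_S],$$
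$$f_S(t)=\frac12\int_0^t|X-m_S(u)|^2du,\qquad\ell(t)=\frac{\rho\,Y_t^X}{1+\rho t}.$$
Here $\hat m_S$ is the estimate of an eavesdropper on $W_S$, and $\ell$ is the linear estimate of $X$.

**Lemma 3.** *For disjoint $S,S'$,*
$$f_S(1)=R_{S^c}+O(\varepsilon^3),\qquad f_\emptyset(t)=\tfrac d2\log(1+\rho t)+O(\varepsilon^3), \tag{5}$$
$$I(W_S;W_{S'}|\mathcal Y_t)=(f_S+f_{S'}-f_\emptyset-f_{S\cup S'})(t)+O(\varepsilon^3), \tag{6}$$
$$\int_0^1|\hat m_S-m_{S^c}|^2dt=O(\varepsilon^3),\qquad R_{\mathcal Q}\le2L\varepsilon^2+O(\varepsilon^3). \tag{7}$$

*Proof.* By (G1), $f_{S'}(t)-f_{S\cup S'}(t)=I(W_S;\mathcal Y_t|\mathcal Y_0,W_{S'})$. With (4), this gives (6) and
$$f_S(1)-f_{\mathcal P\cup\mathcal Q}(1)=R_{S^c}+O(\varepsilon^3).$$
Also $|X-m_\emptyset|^2\le|X-\ell|^2\le d\rho/(1+\rho t)$. Half the integral of the last bound is $\frac d2\log(1+\rho)$, and by (2) the sum-rate falls short of this by at most $O(\varepsilon^3)$. So both $f_{\mathcal P\cup\mathcal Q}(1)$ and the integrated slack in the bound are $O(\varepsilon^3)$. This proves (5).

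By (G1) and (4), $\frac12\int_0^1|X-\hat m_S|^2\ge R_S-O(\varepsilon^3)=f_{S^c}(1)-O(\varepsilon^3)$. Pythagoras' theorem gives the first part of (7).

For a secondary user with vector $h$, the coalition can form $h^T\xi$ plus Gaussian noise of variance
$$h^T(2I-\Pi-hh^T)^{-1}h=\frac{1+\varepsilon^2}{1-\varepsilon^2}.$$
As in the degraded wiretap channel, that user's rate is at most half the logarithm of this ratio, plus $O(\varepsilon^3)$. There are $2L$ such users. ∎

### B. Structure of the Estimates

The next two lemmas show that the estimates depend on only part of the noise. For $B\subseteq\mathcal P$, let $V_B$, $\tau_B$ and $\zeta_B$ be obtained by zeroing the columns or entries outside $B$. Up to invertible linear maps,
$$O_B(t)=\tau_B+\zeta_B+\alpha V_B^TY_t^X,\qquad O_{\mathcal Q}(t)=(\tau'+\zeta',\;\tau+\zeta-\beta V^TY_t^X).$$

**Lemma 4.** *Let $S\subseteq\mathcal P$ or $S=\mathcal Q$. There is a function $u_S(t)$ of $(W_S,O_S(t))$ such that, with $s_S=(1+\rho t)u_S$,*
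$$\int_0^1\big(2\langle u_S,X\rangle-|u_S|^2\big)dt=2R_S+O(\varepsilon^3),\qquad\langle u_S,N_t\rangle=-t|u_S|^2, \tag{8}$$
$$\int_0^1|m_S-\ell-s_S|^2dt=O(\varepsilon^3). \tag{9}$$

*Proof.* The noise in $\Pi_S\mathcal Y_t$ is nonsingular on the range of $\Pi_S$, because the $(\tau,\tau')$ parts of the $h_k$, $k\in S$, are linearly independent. Let $\sigma_1$ and $\sigma_0$ be the gradients of its log-density with and without conditioning on $W_S$. Then $\mathrm E[\sigma_1|O_S]=\sigma_0$. Put $u_S=\Pi(\sigma_1-\sigma_0)$. By (G2),
$$2\tfrac d{dt}I(W_S;O_S(t))=2\langle u_S,X\rangle-|u_S|^2 .$$
With (4), this gives the first part of (8). Gaussian regression gives $\mathrm E[N_t|W_S,O_S]=-t\Pi\sigma_1$, and hence the second part.

Since $X-\ell=(X-\rho N_t)/(1+\rho t)$, we obtain
$$\begin{aligned}2\langle u_S,X\rangle-|u_S|^2&=2\langle s_S,X-\ell\rangle-|s_S|^2+\rho^2t^2|u_S|^2\\&=|m_S-\ell|^2-|m_S-\ell-s_S|^2+\rho^2t^2|u_S|^2 .\end{aligned}$$
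By (5),
$$\int_0^1|m_S-\ell|^2=\int_0^1|X-\ell|^2-2f_S(1)\le2R_S+O(\varepsilon^3),$$
which is $O(\varepsilon)$. Integrating the previous identity and using $|u_S|^2\le2|m_S-\ell|^2+2|m_S-\ell-s_S|^2$ gives (9). ∎

**Lemma 5.** *For $B\subseteq\mathcal P$, let $\bar m_B(t)=\mathrm E[m_{B^c}(t)\,|\,W,\xi,\zeta_B+\alpha V_B^TN_t]$. Then*
$$\int_0^1|m_{B^c}-\bar m_B|^2dt=O(\varepsilon^3).$$

*Proof.* Regress the noise of $\mathcal Y_t$ on the noise of $O_B(t)$. This writes $\mathcal Y_t$ as a linear function of $O_B(t)$ plus a $G'$-observation with independent noise. The matrix $G'$ is a Schur complement, and
$$z^TG'z=\min_{y\in\operatorname{range}\Pi_B}(z-y)^TG_t(z-y)\le z^T(I-\Pi_B)z .$$
So the $G'$-observation can be replaced by a new one made from $J_B$. Let $m'$ be the value of the estimator $m_{B^c}$ after this replacement.

Both $m_{B^c}$ and $m'$ are computed from $(W_{B^c},\mathcal Y_t,J_B)$ and independent noise, and they have the same mean-square error. They are therefore equally far from $\hat m_B$. They are also independent and identically distributed given $(W,\xi)$ and the noise of $O_B(t)$. Hence
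$$2|m_{B^c}-\bar m_B|^2=|m_{B^c}-m'|^2\le4|m_{B^c}-\hat m_B|^2,$$
and (7) applies. ∎

An eavesdropper can also manufacture an observation of $X$. For $S=B\subseteq\mathcal P$, put $\lambda=\alpha$. For $S=\mathcal Q$, put $\lambda=-\beta$ and $V_S=V$. The map $\xi\mapsto X-\lambda V_S\tau$ vanishes on the range of $\Pi_S$. Applying it to $J_S$ and adding $\lambda V_S(\tau+\zeta)$ gives a function of $(\mathcal Y_0,J_S)$,
$$\tilde X_S=X+\eta,\qquad\operatorname{Cov}\eta=I+2\lambda^2V_SV_S^T,\qquad\mathrm E[\eta\zeta^T]=\lambda V_S. \tag{10}$$
The Gaussian pair $(\eta,\zeta)$ is independent of $(W,\xi,\zeta',N)$.

### C. Decoupling the Secondary Users

**Lemma 6.** *For $t\in[0,1]$,*
$$f_{\mathcal P}(t)=tR_{\mathcal Q}+O(\varepsilon^3),\qquad f_\emptyset(t)-f_{\mathcal Q}(t)=tR_{\mathcal Q}+O(\varepsilon^3),\qquad I(W_{\mathcal P};W_{\mathcal Q}|\mathcal Y_t)=O(\varepsilon^3).$$

*Proof.* Let $\{S,S'\}=\{\mathcal P,\mathcal Q\}$, with coefficients $\lambda,\lambda'$, so that $\lambda\lambda'=-\alpha\beta$. For small $\varphi$ we have $\alpha\beta\|V\|^2\le1$. We can therefore add independent noise to $t\tilde X_S$ to obtain $\tilde Y=tX+\tilde N$ with $\operatorname{Cov}\tilde N=t(1+2|\lambda/\lambda'|)I$. Then
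$$\operatorname{Cov}(\zeta+\lambda'V^T\tilde N)=I+t\lambda'^2V^TV=\operatorname{Cov}(\zeta+\lambda'V^TN_t).$$
So putting $\tilde Y$ in place of $Y_t^X$ produces, from $(\mathcal Y_0,J_S)$, a copy of $O_{S'}(t)$ with exactly the right joint law with $(W,\xi)$.

*The case $S=\mathcal P$.* The eavesdropper can compute a copy of $u_{\mathcal Q}(t)$, so $|X-\hat m_{\mathcal P}(0)|^2\le|X-u_{\mathcal Q}(t)|^2$. Averaging over $t$ with (8) bounds this by $d\rho-2R_{\mathcal Q}+O(\varepsilon^3)$. By (7), (G1) and $\rho R_{\mathcal Q}=O(\varepsilon^3)$,
$$f_{\mathcal Q}(t)\le\tfrac d2\log(1+\rho t-2tR_{\mathcal Q}/d)+O(\varepsilon^3)=f_\emptyset(t)-tR_{\mathcal Q}+O(\varepsilon^3). \tag{11}$$

*The case $S=\mathcal Q$.* The eavesdropper can compute a copy $\tilde u$ of $u_{\mathcal P}(t)$, as well as $\tilde s=(1+\rho t)\tilde u$ and $\tilde\ell=\rho\tilde Y/(1+\rho t)$. The covariance of $\tilde N$ with the noise in the copy of $O_{\mathcal P}$ is $t(\alpha+\beta)V$, in place of $t\alpha V$ for the original. Hence $\langle\tilde u,\tilde N\rangle=(1+\beta/\alpha)\langle u_{\mathcal P},N_t\rangle$. Expanding the squares and using (8),
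$$|X-\tilde\ell-\tilde s|^2-|X-\ell-s_{\mathcal P}|^2=\frac{2t\beta}\alpha\Big(\frac{d\rho^2}{(1+\rho t)^2}-\rho|u_{\mathcal P}|^2\Big)\le O(\varepsilon^3).$$
Moreover $|X-\ell-s_{\mathcal P}|^2=|X-m_{\mathcal P}|^2+|m_{\mathcal P}-\ell-s_{\mathcal P}|^2$. Averaging over $t$ with (5) and (9) gives $|X-\hat m_{\mathcal Q}(0)|^2\le2R_{\mathcal Q}+O(\varepsilon^3)$. The error of $\hat m_{\mathcal Q}(t)$ decreases with $t$, so (7) yields
$$f_{\mathcal P}(t)\le tR_{\mathcal Q}+O(\varepsilon^3). \tag{12}$$

Inserting (11) and (12) into (6) bounds the mutual information. Since it is nonnegative, (11) and (12) are equalities up to $O(\varepsilon^3)$. ∎

From now on $t\in[0,\frac12]$. We write
$$\langle F,F'\rangle_*=2\int_0^{1/2}\langle F(t),F'(t)\rangle dt,\qquad|F|_*^2=\langle F,F\rangle_*,$$
and $F\approx F'$ means $|F-F'|_*=o(\varepsilon)$.

Let $q=m_{\mathcal Q}-m_\emptyset$ be the contribution of the secondary messages. By Lemma 6, (7) and (2),
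$$\int_0^t|q|^2=2tR_{\mathcal Q}+O(\varepsilon^3),\qquad\alpha|q|_*\le8\sqrt L\,\rho+o(\varepsilon). \tag{13}$$

**Lemma 7.** *For every $A\subseteq\mathcal P$, we have $m_{A\cup\mathcal Q}\approx m_A+q$. In particular, $X\approx m_{\mathcal P}+q$.*

*Proof.* Let $\pi=\mathrm E[m_A-m_\emptyset|W_{\mathcal Q},\mathcal Y_t]$. Draw $X^\circ$ from the law of $X$ given $(W_A,\mathcal Y_t)$, conditionally independently of $W_{\mathcal Q}$. Let $Y^\circ$ be a $(1-t)I$-observation of $X^\circ$.

The pair $(X^\circ,\mathcal Y_t)$ has the law of $(X,\mathcal Y_t)$. The error in estimating $X^\circ$ from $(W_{\mathcal Q},\mathcal Y_t)$ is $|X-m_\emptyset|^2-|\pi|^2$. By data processing and (G1),
$$\begin{aligned}I(W_A;W_{\mathcal Q}|\mathcal Y_t)&\ge I(Y^\circ;W_{\mathcal Q}|\mathcal Y_t)\\&\ge f_\emptyset(1)-f_\emptyset(t)-\frac d2\log\Big(\frac{1+\rho}{1+\rho t}-\frac{1-t}d|\pi|^2\Big).\end{aligned}$$
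Lemma 6 and (5) give $|\pi|^2=O(\varepsilon^3)$. Expanding the square and using the tower property,
$$|m_{A\cup\mathcal Q}-m_A-q|_*^2=4(f_A+f_{\mathcal Q}-f_\emptyset-f_{A\cup\mathcal Q})(\tfrac12)+2\langle\pi,q\rangle_* .$$
By (6), Lemma 6 and (13), this is $O(\varepsilon^{5/2})$. The last claim follows because $X\approx m_{\mathcal P\cup\mathcal Q}$ by (5). ∎

### D. Extraction of a Tiling

For $B\subseteq\mathcal P$, define the random $dn\times dn$ matrix
$$\Phi_B(t)=\mathrm E\big[q(t)\,(\alpha V_B\zeta)^T\,\big|\,W,\xi\big].$$
These matrices are additive: $\Phi_B=\sum_{b\in B}\Phi_b$. By Bessel's inequality and (13),
$$|\Phi_B|_*\le\alpha\|V\||q|_*\le8\sqrt L\,\|V\|\rho+o(\varepsilon). \tag{14}$$
We will show that the matrices $\Phi_b/\rho$ nearly form a tiling.

**Lemma 8.** *We have $\Phi_{\mathcal P}\approx\rho I$. For each $b$, there are random matrices $p_b(t)\succeq0$ with $\Phi_b\approx\rho\,v_bv_b^T\otimes p_b$.*

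*Proof.* By (13), times $t<\sqrt\varepsilon$ contribute $o(\varepsilon)$ to $|\Phi_B|_*$, and the same is true of $|\rho I|_*$. We may therefore restrict to $t\ge\sqrt\varepsilon$.

Let $A=\mathcal P\setminus B$. By Lemmas 4, 5 and 7, $q\approx\bar m_B-\ell-s_A$. The last two terms do not depend on $\zeta_B$, so
$$\Phi_B\approx\mathrm E[\bar m_B(\alpha V_B\zeta)^T|W,\xi]=t^{-1}\mathrm E[\bar m_BN_t^T|W,\xi].$$
The equality holds because $N_t-t\alpha V_B\zeta$ is independent of $\zeta_B+\alpha V_B^TN_t$.

The map $F\mapsto t^{-1}\mathrm E[FN_t^T|W,\xi]$ has norm at most $t^{-1/2}\le\varepsilon^{-1/4}$. It therefore sends errors of size $O(\varepsilon^{3/2})$ to errors of size $o(\varepsilon)$. By Lemma 5, Gaussian integration by parts and (G1),
$$\Phi_B\approx t^{-1}\mathrm E[m_{B^c}N_t^T|W,\xi]=\mathrm E\big[\operatorname{Cov}(X|W_{B^c},\mathcal Y_t)\,\big|\,W,\xi\big]\succeq0. \tag{15}$$

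For $B=\{b\}$, the definition gives $\Phi_b=\Phi_b(v_bv_b^T\otimes I)$. The right side of (15) is symmetric. It therefore changes by $o(\varepsilon)$ when multiplied on both sides by $v_bv_b^T\otimes I$, and this defines $p_b$.

For $B=\mathcal P$, use (9) to replace $m_{\mathcal Q}$ by $\ell+s_{\mathcal Q}$ in (15). The term $\ell$ gives $\rho I/(1+\rho t)\approx\rho I$. Since $N_t+t\beta V\zeta$ is independent of the noise of $O_{\mathcal Q}$, the term $s_{\mathcal Q}$ gives $-\mathrm E[s_{\mathcal Q}(\beta V\zeta)^T|W,\xi]$. This has norm $O(\varepsilon^2)$, because $s_{\mathcal Q}\approx q$ by (9). ∎

Orthogonality will come from the increments $D_S(t)=m_S(t+\frac12)-m_S(t)$. Each $m_S$ is a martingale in $t$, so
$$|D_S|_*^2=4\big(2f_S(\tfrac12)-f_S(1)\big). \tag{16}$$
In particular, $D_{\mathcal P}\approx0$ by Lemma 6, and $|D_\emptyset|_*^2=d\rho^2/2+O(\varepsilon^3)$ by (5).

**Lemma 9.** *If $A$ and $B$ partition $\mathcal P$, then*
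$$|D_A|_*\le\tfrac1{\sqrt2}|\Phi_B|_*+2\alpha^2\|V\|^2|q|_*+o(\varepsilon).$$

*Proof.* Let $m'_A(t)=\mathrm E[X|W_A,\tau_A+\zeta_A,Y_t^X]$ for $t\in[0,1]$, and let $\mu(t)=m'_A(t+\frac12)-m'_A(t)$. The vector $\ell+s_A$ is a function of the variables conditioned on here. So $\int_0^1|m_A-m_A'|^2=O(\varepsilon^3)$ by (9), and $\mu\approx D_A$. The martingale property gives
$$|\mu|^2=\langle\mu,X-m'_A(t)\rangle .$$

*Simulating the increment.* Since $\alpha^2\|V\|^2\le1/2$, we can add independent noise to $\frac12\tilde X_B$ to obtain $\frac12X+g/\sqrt2$, with $g$ standard Gaussian. By (10), the cross-covariance of $g$ and $\zeta_B$ is
$$\Lambda=\alpha V_B/\sqrt2 .$$
The pair $(g,\zeta_B)$ is independent of $\mathcal H=(W,\xi,\zeta_A,\zeta',N_t)$.

Let $\tilde\mu$ be $\mu$ evaluated with $\frac12X+g/\sqrt2$ in place of $Y^X_{t+1/2}-Y^X_t$. Then $(\tilde\mu,\mathcal H)$ has the same law as $(\mu,\mathcal H)$. Also, $\tilde\mu$ is computed from $(W_{B^c},\mathcal Y_t,J_B)$ and independent noise, so it is orthogonal to $X-\hat m_B(t)$. Hence, exactly,
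$$|\mu|^2=\langle\tilde\mu,\;\hat m_B(t)-m'_A(t)\rangle .$$
Put $r=\bar m_B-m'_A$. By (7) and Lemmas 5 and 7, we have $\hat m_B-m_A'\approx r\approx q$. So
$$|\mu|_*^2\le\langle\tilde\mu,r\rangle_*+o(\varepsilon)|\mu|_* .$$
Given $\mathcal H$, the vector $\tilde\mu$ is a function of $g$, and $r$ is a function of $\zeta_B$. We apply (G3) and bound its three terms.

*The constant term.* It equals $\langle\mu,r\rangle$, because $\mu$ and $r$ are independent given $\mathcal H$. By Lemma 7, $r\approx X-m_{\mathcal P}(t)$. Moreover $\langle\mu,X-m_{\mathcal P}(t)\rangle=\langle\mu,D_{\mathcal P}\rangle$, and $D_{\mathcal P}\approx0$. This term contributes $o(\varepsilon)|\mu|_*$.

*The linear term.* By Bessel's inequality it is at most $|\mu||\Psi\Lambda^T|$, where
$$\Psi=\mathrm E[r\zeta_B^T|\mathcal H]=\mathrm E[\bar m_B\zeta_B^T|\mathcal H].$$
Since $r\approx q$, we have $\mathrm E[\Psi|W,\xi]\Lambda^T\approx\Phi_B/\sqrt2$.

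It remains to bound the fluctuation of $\Psi$. Given $(W,\xi)$, the vector $\bar m_B$ is a function of $\zeta_B+\nu$, where $\nu=\alpha V_B^TN_t$. So $\Psi$ is a function of $\nu$. Its derivative is the tensor of second Hermite coefficients of $\bar m_B$ in $\zeta_B$. These are also the coefficients of $r$, so the derivative has squared norm at most $2|r|^2$. As $\|\operatorname{Cov}\nu\|\le\alpha^2\|V\|^2/2$, the Gaussian Poincaré inequality gives
$$|\Psi-\mathrm E[\Psi|W,\xi]|\le\alpha\|V\||r| .$$
The linear term thus contributes at most $\frac1{\sqrt2}|\mu|_*\big(|\Phi_B|_*+\alpha^2\|V\|^2|r|_*+o(\varepsilon)\big)$.

*The remainder.* It contributes at most $\frac12\alpha^2\|V\|^2|\mu|_*|r|_*$.

Adding the three bounds and using $r\approx q$ and $\mu\approx D_A$ completes the proof. ∎

**Theorem 2.** *If $\delta(V)>0$, then for every sufficiently small $\theta$, we have $C(H,P)<R^*$ for all sufficiently small admissible $\varphi$.*

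*Proof.* Suppose that $C(H,P)\ge R^*$ along a sequence $\varphi\to0$, so that Lemmas 3–9 apply. Let $A=\{a\}$ and $B=\mathcal P\setminus A$, and put $F=f_A+f_B-f_\emptyset-f_{\mathcal P}$. By (6), $F(\frac12)\ge-O(\varepsilon^3)$. By (5), $F(1)=O(\varepsilon^3)$. So (16) gives
$$|D_A|_*^2+|D_B|_*^2\ge|D_\emptyset|_*^2-O(\varepsilon^3)=\tfrac12d\rho^2-O(\varepsilon^3).$$
Apply Lemma 9 to both terms on the left. By (13) and (14), there is a constant $c$ that depends on $V$ but not on $\theta$, such that
$$d\rho^2\le|\Phi_A|_*^2+|\Phi_B|_*^2+2c\,\alpha\rho^2+o(\varepsilon^2).$$
On the other hand, Lemma 8 gives $|\Phi_A+\Phi_B|_*^2=d\rho^2+o(\varepsilon^2)$. Subtracting,
$$\sum_{b\ne a}\langle\Phi_a,\Phi_b\rangle_*\le c\,\alpha\rho^2+o(\varepsilon^2).$$
Sum over $a$ and divide by $\rho^2$. The matrices $k_a=v_av_a^T\otimes p_a$ of Lemma 8 then satisfy
$$\Big|\sum_ak_a-I\Big|_*^2+\sum_{a\ne b}\langle k_a,k_b\rangle_*\le Lc\,\alpha+o(1).$$
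The left side is an average, over $t$ and $(W,\xi)$, of quantities that are each at least $\delta(V)$. Hence $\delta(V)\le Lc\,\alpha$, which is false for small $\theta$. ∎

## VI. Uncomputability of the Secrecy Sum Capacity

We now combine the two bounds.

**Theorem 3.** *Consider triples $(H,P,r)$, where $H$ is a square invertible rational matrix and $P,r$ are positive rationals. The set of triples with $C(H,P)<r$ is not recursively enumerable. Consequently, no algorithm computes $C(H,P)$ to a prescribed accuracy, and no algorithm produces a sequence of upper bounds converging to it.*

*Proof.* Given a Turing machine, compute the frame of Lemma 1. If the machine halts, Theorem 1 gives $C(H,P)\ge R^*$ for every admissible $(\theta,\varphi)$. If it does not halt, Theorem 2 gives $C(H,P)<R^*$ for some admissible pair.

So the machine runs forever if and only if there are an admissible pair and a rational $r$ with
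$$C(H,P)<r<R^* .$$
Admissible pairs can be listed, $H$ and $P$ can be computed from them, and $R^*$ is a computable number. An enumeration of the triples with $C(H,P)<r$ would therefore enumerate the machines that never halt, which is impossible. Either of the two algorithms in the statement would provide such an enumeration. ∎

The secrecy capacity region determines the sum capacity, so it has no computable description either. The theorem also limits the standard coding schemes.

**Corollary 1.** *For every computable function $N(K)$, there is a channel with $M=K$ on which $C(H,P)$ strictly exceeds the supremum of the sum of the rates (3) over Gaussian schemes with block length and auxiliary dimensions at most $N(K)$.*

*Proof.* For fixed dimensions, $\exp(2n\sum_kR_k)$ is a semialgebraic function of the joint covariance, on a semialgebraic set. Its supremum is computable by the Tarski–Seidenberg theorem. If these schemes always achieved the capacity, it would be computable. ∎

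These schemes include secret dirty-paper coding, artificial noise, and the linear precoders and power allocations of [10].

## VII. Conclusions

In this paper, we showed that the secrecy sum capacity of the multi-user MIMO downlink with colluding users cannot be computed. This holds even though the same channel has a computable capacity region without secrecy, and a computable secrecy capacity for each message taken alone. The two-user formulas therefore have no computable extension to all $K$, and no effective family of converse bounds is tight on every channel.

Our channels are specially constructed, their number of users is unbounded, and the rate differences involved are small. The result does not rule out coarse approximations, or exact formulas for special classes such as large random channels. It also concerns algorithms that work for all channels, and does not exhibit one channel whose capacity is a noncomputable number. Whether such a channel exists, and whether the capacity is computable for three single-antenna users, are left for future work.
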